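\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}

\title[Monotone schemes for degenerate Isaacs equations]{Convergence rates of monotone schemes for degenerate Isaacs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Monotone schemes for Isaacs equations converge to the viscosity solution. However, when the equation is of second order, degenerate and nonconvex, error bounds have been known only in special cases. We prove an error bound in every dimension, for every stable monotone scheme whose consistency error is a power of the discretization parameter $h$. The bound is a negative power of $|\log h|$ in general, and a positive power of $h$ for equations in two variables. The general bound is obtained by treating the averages of a Hessian over dyadic cubes as a martingale.

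\medskip
\noindent Keywords: Isaacs equation, viscosity solution, monotone scheme, error estimate, stochastic differential game
\end{abstract}

\section{Introduction}

The value of a zero-sum stochastic differential game is the viscosity solution of an Isaacs equation \cite{FS}. In practice it is computed by finite differences or by dynamic programming in discrete time. By the theorem of Barles and Souganidis \cite{BS}, such schemes converge if they are monotone, stable and consistent. That theorem rests on compactness and says nothing about the size of the error. Our aim is to bound the error without assuming convexity or uniform ellipticity.

The equations considered are
\begin{equation}\label{eq:pde}
F(x,v,Dv,D^2v)=0\qquad\text{in an open set }\Omega\subset\R^N,
\end{equation}
where
\[
F(x,s,p,X)=\inf_\alpha\sup_\beta\big\{-\tfrac12\tr(\sigma\sigma^TX)-b\cdot p+\kappa s-f\big\}.
\]
The coefficients $\sigma,b,\kappa,f$ depend on $x$ and on the controls $\alpha,\beta$, which range over arbitrary sets. The matrix $\sigma$ may have any rank. The approximation $u_h$ is defined on a set of nodes $\G_h$ and solves
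\begin{equation}\label{eq:scheme}
S_h(x,u_h)=0,\qquad x\in\G_h^\circ,
\end{equation}
where $\G_h^\circ\subset\G_h$ is the set of interior nodes. For problems in the whole space with a $\theta$-H\"older solution, we show that
\[
\sup_{\G_h}|u_h-v|\le C|\log h|^{-\theta\gamma}\qquad\text{for every }0<\gamma<\frac1{\max\{4,N\}}.
\]
For $N=2$ the logarithm is replaced by a power of $h$. We do not prove an algebraic rate for $N\ge3$, and we do not claim that the exponents are optimal.

Section~\ref{sec:background} collects the tools. Section~\ref{sec:flat} contains the martingale argument, which shows that a function with bounded Hessian is close to a quadratic polynomial on a ball of controlled size. In Section~\ref{sec:test} this yields a version of the Crandall--Ishii theorem on sums in which one test function touches on a whole ball. The error bound is proved in Section~\ref{sec:error}. It is improved for $N=2$ in Section~\ref{sec:plane} and extended to time dependent problems in Section~\ref{sec:time}.

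Error bounds for monotone schemes have a long history. First order equations were treated by Crandall and Lions \cite{CL}. For second order Bellman equations, algebraic rates go back to Krylov \cite{Kry00}; see also \cite{BJ,JPR} and the recent work \cite{XY}. These proofs mollify a sub- or supersolution, and this requires convexity. For uniformly elliptic nonconvex equations, algebraic rates were obtained by Caffarelli and Souganidis \cite{CS}, and later by Turanova \cite{Tur} and Krylov \cite{Kry15}.

Much less is known when both convexity and uniform ellipticity fail. There are results in one space dimension \cite{Jak04}, for obstacle problems \cite{BMZ,Jak06}, and for nonlocal equations of order below two \cite{BCJ}. The general second order case is left open in these works, and we know of no earlier rate for it, even for $N=2$.

The method comes from Aalto's analysis of the sampled Kalman filter \cite{Aalto}. There a grid is halved repeatedly, the successive conditional expectations form a martingale, and a telescope identity turns a qualitative convergence theorem into a rate. Aalto bounds each increment in order to bound the sum. Here the sum is bounded in advance, and we conclude that some increment is small. This use of a square sum is known in analysis as quantitative differentiation, see \cite{Dor}. The plan of looking for a good quadratic approximation at a contact point is that of \cite{CS}, where it is supplied by uniformly elliptic regularity theory.

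\subsubsection*{Notation and standing assumptions}
\begin{itemize}
\item[$\circ$] Matrices carry the Frobenius norm. $B_\rho(z)$ is an open ball, $B_\rho=B_\rho(0)$, and $\avg_R$ is the mean over a set $R$. A \emph{quadratic} is a polynomial of degree at most two. We write $F[\varphi](x)=F(x,\varphi(x),D\varphi(x),D^2\varphi(x))$.
\item[$\circ$] (A1) The coefficients are bounded by $L$ and $L$-Lipschitz in $x\in\R^N$, and $\kappa\ge1/L$.
\item[$\circ$] (A2) The function $v:\R^N\to\R$ is a viscosity solution of \eqref{eq:pde} in $\Omega$, with $|v|\le L$ and $|v(x)-v(y)|\le L|x-y|^\theta$ for some $\theta\in(0,1]$.
\item[$\circ$] (A3) The set $\G_h\subset\R^N$ is closed and nonempty, and $0<h\le1/3$. The solution $u_h$ of \eqref{eq:scheme} is continuous on $\G_h$, and $|u_h|\le L$.
\item[$\circ$] (A4) The scheme is \emph{monotone}: if $\varphi\le\psi$ are bounded and continuous on $\G_h$ and $\varphi(x)=\psi(x)$, then $S_h(x,\varphi)\ge S_h(x,\psi)$. It is \emph{consistent}: for some $a>0$ and $k\ge2$, all $x\in\G_h^\circ$ and all $\varphi\in C_b^\infty(\R^N)$,
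\[
|S_h(x,\varphi)-F[\varphi](x)|\le Lh^a\big(1+\|\varphi\|_{C^k}\big).
\]
\item[$\circ$] The positive constants $C,c$ depend only on $N$, $L$ and the fixed exponents, unless stated otherwise.
\end{itemize}

\section{Background and preliminary results}\label{sec:background}

\subsection{Martingales}
The increments of a square integrable martingale $M_j$ with values in a Hilbert space are orthogonal. This gives the telescope identity \cite[Lemma~1]{Aalto}
\begin{equation}\label{eq:tele}
\sum_{j=i}^{i+J-1}\mathbb{E}|M_{j+1}-M_j|^2=\mathbb{E}|M_{i+J}-M_i|^2\le\mathbb{E}|M_{i+J}|^2.
\end{equation}
Our probability space will be a cube with normalized Lebesgue measure.

\subsection{Semiconvex functions}
A function $U$ is \emph{$K$-semiconvex} if $U+K|z|^2$ is convex, and $V$ is \emph{$K$-semiconcave} if $-V$ is $K$-semiconvex. Suppose that $U$ is $K$-semiconvex, $P$ is smooth, and $U-P$ has a local maximum at $z$. Then $U$ is differentiable at $z$, and for all $z'$,
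\begin{equation}\label{eq:semi}
D^2P(z)\ge-2KI,\qquad U(z')\ge U(z)+DP(z)\cdot(z'-z)-K|z'-z|^2.
\end{equation}
We shall work with pairs of functions on $\R^N$ such that
\begin{equation}\label{eq:pair}
U\text{ is $1$-semiconvex},\quad V\text{ is $1$-semiconcave},\quad U\le V,\quad U(0)=V(0).
\end{equation}
The supporting planes of $U+|z|^2$ and $V-|z|^2$ at the origin must then coincide. Hence, for some affine function $\ell$,
\begin{equation}\label{eq:affine}
\ell-|z|^2\le U\le V\le\ell+|z|^2.
\end{equation}

The first lemma is a form of Ilmanen's interposition lemma; compare \cite{LL}.

\begin{lemma}\label{lem:inter}
Under \eqref{eq:pair} there is a least $2$-semiconcave function $w\ge U$. It belongs to $C^{1,1}$, and $-2I\le D^2w\le4I$ almost everywhere.
\end{lemma}
\begin{proof}
The infimum $w$ of all $2$-semiconcave majorants of $U$, one of which is $V$, is $2$-semiconcave. For fixed $y$, the function $\frac12[w(z+y)+w(z-y)]+|y|^2$ is another such majorant, because $U$ is $1$-semiconvex. It is therefore at least $w(z)$. Thus the continuous function $w+|z|^2$ is midpoint convex, and hence convex.
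\end{proof}

The second is Jensen's lemma \cite[Lemma~A.3]{CIL} in integral form.

\begin{lemma}\label{lem:contact}
Let $W$ be continuous on $\R^N$ or on a closed ball, and locally semiconvex in the interior. Assume that $W-p\cdot z$ attains its maximum whenever $|p|\le\lambda/2$, and that the set $E$ of all these maximum points lies in a compact subset of the interior. Then $D^2W\le0$ almost everywhere on $E$, and
\[
|B_{\lambda/2}|\le\int_E|\det D^2W|.
\]
\end{lemma}
\begin{proof}
The set $E$ is compact, $W$ is differentiable on $E$, and $DW$ maps $E$ onto $\overline B_{\lambda/2}$. Let $z,z'\in E$ have gradients $p,p'$, and let $t=|z-z'|$ be small. For a unit vector $e$ put $\zeta=z'+te$. With a local semiconvexity constant $K$,
\begin{align*}
W(z)+p\cdot(\zeta-z)-4Kt^2\le W(\zeta)&\le W(z')+tp'\cdot e\\
&\le W(z)+p\cdot(z'-z)+tp'\cdot e.
\end{align*}
Hence $|p-p'|\le4Kt$, and $DW$ is locally Lipschitz on $E$. The claim follows from the area formula and Aleksandrov's theorem on second derivatives.
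\end{proof}

\begin{lemma}\label{lem:touch}
Let $\phi$ be continuous and $P$ a quadratic. Assume that $\phi\le P+\lambda\rho^2$ on $\overline B_\rho(z_0)$ and $\phi(z_0)\ge P(z_0)-\lambda\rho^2$. Then there is $z_+\in B_{\rho/2}(z_0)$ at which $\phi-P-9\lambda|z-z_0|^2$ attains its maximum over $B_{\rho/2}(z_+)$.
\end{lemma}
\begin{proof}
A maximum point $z_+$ over $\overline B_\rho(z_0)$ satisfies $9\lambda|z_+-z_0|^2\le2\lambda\rho^2$.
\end{proof}

\section{Approximation by quadratics}\label{sec:flat}

From now on $q>\max\{2,N/2\}$ is fixed, $0<\lambda\le1$, and $R_0=[-\frac12,\frac12]^N$.

\begin{proposition}\label{prop:flat}
Let $w\in C^{1,1}(\R^N)$ satisfy $-4I\le D^2w\le4I$, and let $E\subset R_0$ have measure at least $c_0\lambda^N$, where $c_0>0$. Then there are a point $z_0\in E$, a radius $\rho\ge\exp(-C\lambda^{-q})$ and a quadratic $P$ such that
\[
\overline B_\rho(z_0)\subset R_0,\qquad|w-P|\le\lambda\rho^2\ \text{ on }\overline B_\rho(z_0).
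\]
Here $C$ depends only on $N$, $q$ and $c_0$.
\end{proposition}

\begin{proof}
We first define a martingale on dyadic cubes. Then we show that $w$ is almost quadratic on any cube where the martingale increment is small. Finally we show that the central parts of such cubes cannot all miss $E$.

{\bf (I) The martingale.} Fix $s$ with $\max\{2,N/2\}<s<q$. Let $\tau\in(0,\frac12]$ be a parameter to be chosen, and let $m\ge2$ be the least integer with $2^{-m}\le\tau^2$. The dyadic subcubes of $R_0$ with side $2^{-jm}$ form \emph{generation} $j$. On each of them let $M_j$ be the mean of $D^2w$. Then $M_j$ is a martingale and $|M_j|^2\le16N$. Call a cube $R$ of generation $j$ \emph{calm} if
\[
\avg_R|M_{j+1}-M_j|^2\le\tau^s.
\]
The \emph{core} of $R$ is the concentric cube with half its side. Since $m\ge2$, the core is a union of cubes of generation $j+1$.

{\bf (II) Calm cubes.} Let $R$ be calm, of generation $j$ and side $l$. Replacing $w$ by $l^{-2}w(l\,\cdot)$, we may take $l=1$. Let $X$ be the value of $M_j$ on $R$, and let $R^*$ be the concentric cube of side $3/4$. As $s>2$ and the martingale is bounded,
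\[
\|M_{j+1}-X\|_{L^s(R)}\le C\tau.
\]
Let $\varphi$ be an even standard mollifier supported in $B_{\tau/8}$. On $R^*$ we have $|w-w*\varphi|\le C\tau^2$ and
\[
D^2(w*\varphi)-X=\varphi*(M_{j+1}-X)+\varphi*(D^2w-M_{j+1}).
\]
The first term has $L^s(R^*)$-norm at most $C\tau$. In the second, $D^2w-M_{j+1}$ is bounded and has mean zero on cubes of side at most $\tau^2$. On each of these cubes $\varphi$ oscillates by at most $C\tau^{-N-1}\tau^2$, and those that meet its support have total volume at most $C\tau^N$. So the second term is bounded by $C\tau$.

Now apply the Poincar\'e inequality twice, and the embedding $W^{2,s}\subset L^\infty$, valid for $s>N/2$. Scaling back, we obtain a quadratic $P$ with
\[
|w-P|\le C_0\tau l^2\quad\text{on }R^*,
\]
where $C_0\ge1$ does not depend on $\tau$. Choose $\tau=\lambda/(64C_0)$. Then every point $z_0$ in the core of $R$ has the required properties, with $\rho=l/8$.

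{\bf (III) Covering.} Put $J=\lceil32N\tau^{-s}\rceil$, and let $R'$ be any cube of generation $i$. By \eqref{eq:tele} on $R'$, there is $j$ with $i\le j<i+J$ and
\[
\avg_{R'}|M_{j+1}-M_j|^2\le16N/J\le\tau^s/2.
\]
By Markov's inequality, the calm cubes of generation $j$ fill at least half of $R'$. Their cores fill at least the fraction $2^{-N-1}$. The rest of $R'$ is a union of cubes of generation $i+J$, and the argument applies to each of these.

After $n$ rounds, starting from $R_0$, the uncovered set has measure at most $(1-2^{-N-1})^n$. This is less than $|E|$ for some $n\le C\log(2/\lambda)$. So a point of $E$ lies in the core of a calm cube of side at least $2^{-mJn}$. Finally, $mJn\le C\lambda^{-s}\log^2(2/\lambda)\le C\lambda^{-q}$.
\end{proof}

A lacunary series shows that the radius in Proposition~\ref{prop:flat} can really be exponentially small.

\begin{example}\label{ex:lac}
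Let $w(z)=K^{-1}\sum_{i=1}^K8^{-2i}\cos(8^iz)$ on $\R$, so that $|w''|\le1$. Consider an interval of radius $\rho\in[8^{1-K},1]$, and choose $j$ with $8^{1-j}\le\rho<8^{2-j}$. The interval contains four consecutive multiples of $\pi8^{-j}$. Take the third difference of $Kw$ at these points. The terms with $i>j$ vanish, the term $i=j$ has modulus $8\cdot8^{-2j}$, and the others add up to at most $(\pi^3/7)8^{-2j}<5\cdot8^{-2j}$. Third differences of quadratics vanish, so $\sup|w-P|\ge c\rho^2/K$ on the interval for every quadratic $P$. Thus accuracy $\lambda<c/K$ requires $\rho<8^{1-K}$.
\end{example}

\section{Test functions that touch on a ball}\label{sec:test}

A scheme can only detect a test function that touches on a region much larger than the mesh. We now construct one, first in a normalized situation.

\begin{proposition}\label{prop:touch}
Let $U,V$ satisfy \eqref{eq:pair}, and put $\varrho(\lambda)=\exp(-C\lambda^{-q})$ with a suitable $C$. There are points $z_\pm$ with $|z_\pm|\le\sqrt N$ and quadratics $P_\pm$ such that
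\begin{itemize}
\item[(i)] $U-P_+$ attains its maximum over $B_{\varrho(\lambda)}(z_+)$ at $z_+$;
\item[(ii)] $V-P_-$ has a local minimum at $z_-$;
\item[(iii)] $D^2P_+\le D^2P_-+C\lambda I$ and $|DP_+(z_+)-DP_-(z_-)|\le C$.
\end{itemize}
\end{proposition}

\begin{proof}
The gradient bound follows from (i) and (ii) alone. Indeed, \eqref{eq:semi} with $|z'-z_+|=1$ and \eqref{eq:affine} give $|DP_+(z_+)-D\ell|\le C$, and the same holds for $P_-$.

Put $W=U-V-\lambda|z|^2$. Then $W(0)=0$ and $W\le-\lambda|z|^2$. For $|p|\le\lambda/2$, the maximum points of $W-p\cdot z$ therefore lie in $\overline B_{1/2}\subset R_0$. Since $D^2W\ge-6I$, Lemma~\ref{lem:contact} shows that they form a set $E$ with $|E|\ge c\lambda^N$.

Let $w$ be given by Lemma~\ref{lem:inter}, and take $z_0,\rho,P$ from Proposition~\ref{prop:flat}. As $z_0\in E$, there is $p$ such that
\[
\Psi=V+\lambda|z|^2+p\cdot z+W(z_0)-p\cdot z_0
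\]
lies above $U$ and equals $U$ at $z_0$. The function $\Psi$ is $2$-semiconcave. By the minimality of $w$ we get $U\le w\le\Psi$, with equalities at $z_0$.

Lemma~\ref{lem:touch} now applies to $(U,P)$ and to $(-\Psi,-P)$. It gives (i) and (ii), with radius $\rho/2$, for
\[
P_+=P+9\lambda|z-z_0|^2,\qquad P_-=P-9\lambda|z-z_0|^2-\lambda|z|^2-p\cdot z.
\]
Here $D^2P_+-D^2P_-=38\lambda I$.
\end{proof}

The next result should be compared with the theorem on sums \cite[Theorem~3.2]{CIL}. The new feature is the radius in (i).

\begin{theorem}\label{thm:sums}
Let $\G\subset\R^N$ be closed and nonempty, and let $u\in C(\G)$ and $v\in C(\R^N)$ be bounded by $L$. Let $0<\eta\le1\le\Lambda$ and $0<r\le1$, and put
\[
\Phi(x,y)=u(x)-v(y)-\tfrac\Lambda2|x-y|^2,\qquad\rho=r\,\varrho(\eta/\Lambda).
\]
Then there are $x\in\G$, $y\in\R^N$ and quadratics $P,Q$ such that
\begin{itemize}
\item[(i)] $u-P$ attains its maximum over $\G\cap B_\rho(x)$ at $x$, and $v-Q$ has a local minimum at $y$;
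\item[(ii)] $\Phi(x,y)\ge\sup\Phi-C\Lambda r$;
\item[(iii)] $|DP(x)-\Lambda(x-y)|+|DQ(y)-\Lambda(x-y)|\le C\Lambda r$;
\item[(iv)] $|D^2P|\le C\Lambda$, and for all $\xi,\zeta\in\R^N$,
\[
\xi^TD^2P\,\xi-\zeta^TD^2Q\,\zeta\le2\Lambda|\xi-\zeta|^2+C\eta|\xi|^2.
\]
\end{itemize}
\end{theorem}

\begin{proof}
{\bf (I) Regularization.} Define
\[
U(z)=\max_{x\in\G}\{u(x)-\Lambda|x-z|^2\},\qquad V(z)=\min_y\{v(y)+\Lambda|y-z|^2\}.
\]
These functions are $\Lambda$-semiconvex and $\Lambda$-semiconcave, and $\sup(U-V)=\sup\Phi$. A minimizer for $V(z)$ satisfies $|y-z|^2\le2L$, so $V$ is $C\Lambda$-Lipschitz.

Choose $z_1$ with $(U-V)(z_1)\ge\sup\Phi-\eta r^2$. Let $U-V-\eta|\cdot-z_1|^2$ attain its maximum $\mu$ at $\bar z$. Then $\mu\ge\sup\Phi-\eta r^2$ and $|\bar z-z_1|\le r$. The functions $U$ and $V+\eta|\cdot-z_1|^2+\mu$, evaluated at $\bar z+rz$ and divided by $2\Lambda r^2$, satisfy \eqref{eq:pair}.

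Apply Proposition~\ref{prop:touch} with $\lambda=\eta/\Lambda$, scale back, and move the term $\eta|\cdot-z_1|^2$ into the lower test function. We obtain quadratics $P_\pm$ and points $z_\pm$ within $Cr$ of $\bar z$. The function $U-P_+$ attains its maximum over $B_\rho(z_+)$ at $z_+$, the function $V-P_-$ has a local minimum at $z_-$, and
\begin{equation}\label{eq:match}
D^2P_+\le D^2P_-+C\eta I,\qquad|DP_+(z_+)-DP_-(z_-)|\le C\Lambda r.
\end{equation}
In addition, \eqref{eq:affine} gives $(U-V)(z_+)\ge\mu-C\Lambda r^2$.

{\bf (II) The points.} Let $x$ and $y$ realize $U(z_+)$ and $V(z_-)$. Then
\[
\Phi(x,y)\ge U(z_+)-v(y)-\Lambda|y-z_+|^2\ge(U-V)(z_+)-C\Lambda r,
\]
which proves (ii). The smooth function $z\mapsto u(x)-\Lambda|x-z|^2$ touches $U$ from below at $z_+$, and $z\mapsto v(y)+\Lambda|y-z|^2$ touches $V$ from above at $z_-$. Hence $D^2P_+\ge-2\Lambda I$, $D^2P_-\le2\Lambda I$, and
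\[
DP_+(z_+)=2\Lambda(x-z_+),\qquad DP_-(z_-)=2\Lambda(z_--y).
\]
By \eqref{eq:match}, $|D^2P_+|\le C\Lambda$, and both gradients are within $C\Lambda r$ of $\Lambda(x-y)$.

{\bf (III) The test functions.} Put $P(x')=P_+(x'-x+z_+)$. For $x'\in\G$ we have $u(x')\le U(x'-x+z_+)+\Lambda|x-z_+|^2$, with equality at $x'=x$. This proves (i) for $u$.

Next put $\tilde P=P_--\eta|\cdot-z_-|^2$, so that $D^2\tilde P<2\Lambda I$, and define
\[
Q(y')=\max_z\{\tilde P(z)-\Lambda|y'-z|^2\}.
\]
This is a quadratic. The maximizer $z(y')$ is affine in $y'$, with $z(y)=z_-$, and $DQ(y)=DP_-(z_-)$. So (iii) holds. For $y'$ near $y$,
\[
(v-Q)(y')\ge(V-\tilde P)(z(y'))\ge(V-\tilde P)(z_-)=(v-Q)(y),
\]
which completes (i). Finally,
\[
\zeta^TD^2Q\,\zeta=\max_\xi\{\xi^TD^2\tilde P\,\xi-2\Lambda|\xi-\zeta|^2\},
\]
and (iv) follows from \eqref{eq:match}.
\end{proof}

\section{The error bound}\label{sec:error}

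Let $\err_h(\delta)$ be the supremum of $|u_h-v|$ over the nodes that are not interior or that lie within distance $\delta$ of $\R^N\setminus\Omega$. It is zero if there are no such nodes.

\begin{theorem}\label{thm:main}
Assume \textup{(A1)--(A4)}. Let $0<\gamma<1/\max\{4,N\}$ and $\delta=|\log h|^{-\gamma}$. Then
\begin{equation}\label{eq:main}
\sup_{\G_h}|u_h-v|\le C\delta^\theta+\err_h(C\delta).
\end{equation}
\end{theorem}

\noindent If $\Omega=\R^N$ and all nodes are interior, the last term vanishes. In that case (A2) is not a restriction. Under (A1), the unique bounded solution is H\"older continuous, and it is Lipschitz when $\inf\kappa$ is large compared with the Lipschitz constants of $\sigma$ and $b$ \cite{JK1}. No modulus of continuity is required of $u_h$.

\begin{proof}
We bound $m=\sup(u_h-v)$. The other inequality follows by changing the signs of $u_h$ and $v$. This interchanges $\inf$ and $\sup$ in $F$, which does not affect the argument. Until the last step, $\delta\in(0,1]$ is arbitrary.

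{\bf (I) The points.} Apply Theorem~\ref{thm:sums} to $u_h$ and $v$ with
\[
\eta=\delta^\theta,\qquad\Lambda=\delta^{\theta-2},\qquad r=\delta^2.
\]
Then $\Lambda r=\eta$ and $\rho=\delta^2\varrho(\delta^2)$. Comparing $\Phi(x,y)$ with $\Phi(x,x)$ in (ii) gives $\frac\Lambda2|x-y|^2\le L|x-y|^\theta+C\eta$. Since also $\sup\Phi\ge m$, we get
\begin{equation}\label{eq:points}
|x-y|\le C_1\delta,\qquad m\le u_h(x)-v(y)+C\eta.
\end{equation}
If $x$ is one of the nodes in the definition of $\err_h(C_1\delta)$, then (A2) gives $m\le\err_h(C_1\delta)+C\eta$. If $u_h(x)\le v(y)$, then $m\le C\eta$. We may therefore assume that $x\in\G_h^\circ$, $y\in\Omega$ and $u_h(x)>v(y)$.

{\bf (II) The scheme.} Normalize $P(x)=u_h(x)$. Take a cutoff $0\le\chi\le1$ supported in $B_\rho(x)$, equal to one near $x$, with $|D^j\chi|\le C\rho^{-j}$ for $j\le k$. The function $\varphi=\chi P+(1-\chi)L$ lies above $u_h$ on $\G_h$ and equals $u_h$ at $x$. Also $\|\varphi\|_{C^k}\le C\Lambda\rho^{-k}$. By (A4), $S_h(x,\varphi)\le0$, and so
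\[
F(x,u_h(x),DP(x),D^2P)\le Ch^a\Lambda\rho^{-k}.
\]
Since $v$ is a supersolution, $F(y,v(y),DQ(y),D^2Q)\ge0$.

{\bf (III) Comparison.} Fix the controls. Apply (iv) to the columns of $\sigma(x)$ and $\sigma(y)$, and use \eqref{eq:points}:
\[
\tr(\sigma\sigma^T(x)D^2P)-\tr(\sigma\sigma^T(y)D^2Q)\le2\Lambda L^2|x-y|^2+C\eta\le C\eta.
\]
By (iii),
\[
|b(x)\cdot DP(x)-b(y)\cdot DQ(y)|\le L\Lambda|x-y|^2+C\Lambda r\le C\eta.
\]
Moreover $|f(x)-f(y)|\le C\delta\le C\eta$, and
\[
\kappa(x)u_h(x)-\kappa(y)v(y)\ge L^{-1}(u_h(x)-v(y))-C\eta.
\]
These bounds are uniform in the controls. Subtracting the two inequalities of step (II) gives $u_h(x)-v(y)\le C\eta+Ch^a\Lambda\rho^{-k}$. In all cases, therefore,
\begin{equation}\label{eq:general}
m\le\err_h(C_1\delta)+C\delta^\theta\big(1+h^a\delta^{-2-2k}\varrho(\delta^2)^{-k}\big).
\end{equation}
Now take $\delta=|\log h|^{-\gamma}$, and choose $q>\max\{2,N/2\}$ with $2q\gamma<1$. Then
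\[
\varrho(\delta^2)^{-k}=\exp\big(Ck|\log h|^{2q\gamma}\big)\le Ch^{-a/2},
\]
so the bracket in \eqref{eq:general} is bounded.
\end{proof}

\section{Equations in two variables}\label{sec:plane}

Example~\ref{ex:lac} rules out a polynomial radius in Proposition~\ref{prop:flat}. In the plane, however, the function $w$ of Lemma~\ref{lem:inter} can be replaced by a more regular one.

We use the following classical result, due in essence to Nirenberg \cite{Nir}; see \cite[Chapter~4]{FR}. Let $H$ be a smooth function of symmetric $2\times2$ matrices with $\lambda I\le DH\le I$. Then the equation $H(D^2w)=\text{const}$ in the unit disc, with continuous boundary data, has a solution in $C^\infty(B_1)\cap C(\overline B_1)$. The estimates that we need are derived below, by Bernstein's determinant identity.

\begin{theorem}\label{thm:plane}
Let $N=2$. Then Proposition~\ref{prop:touch} and Theorem~\ref{thm:sums} hold with $\varrho(\lambda)=c\lambda^{33}$. Under \textup{(A1)--(A4)}, the bound \eqref{eq:main} holds with
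\[
\delta=h^{a/(68k+2)}.
\]
\end{theorem}

\begin{proof}
Theorem~\ref{thm:sums} and \eqref{eq:general} use $\varrho$ only through Proposition~\ref{prop:touch}. With the stated $\varrho$ and $\delta$, the bracket in \eqref{eq:general} is bounded. So it suffices to prove (i), (ii) and the Hessian inequality of Proposition~\ref{prop:touch}. Subtracting $\ell$, we may assume $-|z|^2\le U\le V\le|z|^2$.

{\bf (I) An auxiliary equation.} Let $\Y$ be the set of Hessians of the quadratics $Q$ for which $V-Q$ has a local minimum somewhere in $B_1$. Then $-2I\in\Y$, and $Y\le2I$ for all $Y\in\Y$. Writing $X=X^+-X^-$ for the positive and negative parts of a symmetric matrix, define
\[
\Pi(X)=\tr X^+-\lambda\tr X^-=\max_{\lambda I\le A\le I}\tr(AX),\qquad H_0(X)=\inf_{Y\in\Y}\Pi(X-Y).
\]
Then $\Pi(X-2I)\le H_0(X)\le\Pi(X+2I)$, and $H_0\le0$ on $\Y$. For $Z\ge0$ we have $\lambda\tr Z\le H_0(X+Z)-H_0(X)\le\tr Z$. Mollification gives a smooth $H$ with $|H-H_0|\le\lambda$ and $\lambda I\le DH\le I$. Let $w$ solve
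\[
H(D^2w)=2\lambda\ \text{ in }B_1,\qquad w=U\ \text{ on }\partial B_1.
\]
We claim that
\begin{equation}\label{eq:barrier}
U-3(1-|z|^2)\le w\le V.
\end{equation}
Both inequalities hold on $\partial B_1$. At an interior minimum of $V-w$, the matrix $D^2w$ would lie in the closure of $\Y$, giving $H(D^2w)\le\lambda$. At an interior maximum of $U-3(1-|z|^2)-w$, \eqref{eq:semi} would give $D^2w\ge4I$, and so $H(D^2w)\ge3$. Both contradict the equation. This proves \eqref{eq:barrier}, and in particular $|w|\le4$.

{\bf (II) Third derivatives.} Let $\lambda I\le A\le I$, and let $X$ be symmetric with eigenvalues $\mu_1,\mu_2$. Then $\tr(AX)=a_1\mu_1+a_2\mu_2$ with $a_i\in[\lambda,1]$. Squaring and dividing by $a_1a_2$ gives
\[
\lambda|X|^2+2\det X\le\lambda^{-2}(\tr AX)^2.
\]
For smooth compactly supported $\psi$ we have $\int\det D^2\psi=0$. Hence, for any measurable field $A(z)$ of such matrices,
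\begin{equation}\label{eq:bern}
\|D^2\psi\|_{L^2}\le\lambda^{-3/2}\|\tr(AD^2\psi)\|_{L^2}.
\end{equation}

Put $s=\lambda/200$. Let $B'\subset B''\subset B_1$ be concentric discs whose radii differ by $s$, and let $\phi$ be smooth in $B''$. Take a cutoff $\chi\in C_c^\infty(B'')$ equal to one on $B'$, with $|D^j\chi|\le C\lambda^{-j}$ for $j\le2$. With norms in $L^2(B'')$, write
\[
n_0=\|\phi\|+\|\tr(AD^2\phi)\|,\qquad n_1=\|\chi D\phi\|,\qquad n_2=\|\chi^2D^2\phi\|.
\]
Inequality \eqref{eq:bern} for $\chi^2\phi$, and an integration by parts, give
\[
n_2\le C(\lambda^{-5/2}n_1+\lambda^{-7/2}n_0),\qquad n_1^2\le Cn_0(n_2+\lambda^{-1}n_1).
\]
Thus $n_1\le C\lambda^{-5/2}n_0$ and $\|\phi\|_{W^{2,2}(B')}\le C\lambda^{-5}n_0$.

Apply this first to $w$ with $A=\int_0^1DH(tD^2w)\,dt$, for which $\tr(AD^2w)=2\lambda-H(0)$ is bounded by an absolute constant. Then apply it to $\partial_iw$ with $A=DH(D^2w)$, for which $\tr(AD^2\partial_iw)=0$. The result is
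\begin{equation}\label{eq:W32}
\|w\|_{W^{3,2}(B_{1-2s})}\le C\lambda^{-10}.
\end{equation}

{\bf (III) A contact point.} Put $W=U-w-\lambda|z|^2$ on $\overline B_1$. By \eqref{eq:barrier}, $W(0)\ge0$. For $|p|\le\lambda/2$ and $|z|\ge1-4s$, the same inequality gives
\[
W(z)-p\cdot z\le24s-\lambda|z|(|z|-\tfrac12)<0.
\]
So the set $E$ of Lemma~\ref{lem:contact} lies in $B_{1-4s}$. Almost everywhere on $E$ we have $-(4+|D^2w|)I\le D^2W\le0$. By that lemma, \eqref{eq:W32} and the embedding $W^{1,2}\subset L^4$,
\[
c\lambda^2\le\int_E(4+|D^2w|)^2\le C|E|^{1/2}\lambda^{-20}.
\]
Hence $|E|\ge c\lambda^{44}$. For $\rho\le2s$, Fubini's theorem and \eqref{eq:W32} now give a point $z_0\in E$ with
\[
\avg_{B_\rho(z_0)}|D^3w|^2\le C\lambda^{-64}.
\]
By the Poincar\'e and Sobolev inequalities, there is a quadratic $P$ with $|w-P|\le C\lambda^{-32}\rho^3$ on $\overline B_\rho(z_0)$. Choose $\rho=c\lambda^{33}$ so that this bound is at most $\lambda\rho^2$.

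{\bf (IV) The test functions.} Since $z_0\in E$, for some $p$ the function $U-\lambda|z|^2-p\cdot z$, shifted by a constant, lies below $w$ and equals $w$ at $z_0$. Lemma~\ref{lem:touch} gives (i), with radius $\rho/2$, for
\[
P_+=P+\lambda|z|^2+p\cdot z+9\lambda|z-z_0|^2.
\]
Put $X=D^2P_+$. Lemma~\ref{lem:touch} applied to $(-w,-P)$ gives a point where $D^2w\ge D^2P-18\lambda I=X-38\lambda I$. Therefore $H_0(X)\le79\lambda$, and there is $Y\in\Y$ with $\Pi(X-Y)\le80\lambda$.

By \eqref{eq:semi}, $X\ge-2I$, while $Y\le2I$. Thus $\tr(X-Y)^-\le8$, and so $\tr(X-Y)^+\le88\lambda$. This gives $X\le Y+88\lambda I$. The definition of $\Y$ provides $z_-\in B_1$ and a quadratic $P_-$ with Hessian $Y$ satisfying (ii).
\end{proof}

\section{Generalization to time dependent problems}\label{sec:time}

As no ellipticity was assumed, time can be treated as one more variable. Consider
\begin{equation}\label{eq:para}
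v_t+F(t,x,v,D_xv,D_x^2v)=0\ \text{ in }(0,T]\times\R^d,\qquad v(0,\cdot)=g.
\end{equation}
The coefficients and $g$ are bounded and Lipschitz in $(t,x)$, uniformly in the controls, and $\kappa$ may have any sign. The unique bounded solution is Lipschitz in $x$ and $\frac12$-H\"older in $t$ \cite{JK2}.

\begin{corollary}\label{cor:para}
Let $\G_h\subset[0,T]\times\R^d$, let the interior nodes be those with $t>0$, and let $u_h=g$ at the other nodes. Assume \textup{(A3)}, and \textup{(A4)} for the operator in \eqref{eq:para}. Then for every $0<\gamma<1/\max\{4,d+1\}$,
\[
\sup_{\G_h}|u_h-v|\le C|\log h|^{-\gamma/2}.
\]
If $d=1$, the error is at most $Ch^{a/(136k+4)}$. The constants also depend on $T$ and the bounds on the data.
\end{corollary}

\begin{proof}
Extend the coefficients to be constant in $t$ outside $[0,T]$, solve \eqref{eq:para} up to time $T+1$, and extend $v$ to be constant in $t$ outside $[0,T+1]$. Put $\mu=1+\sup|\kappa|$. Let $\Theta\in C_b^\infty(\R)$ have a positive lower bound and equal $e^{\mu t}$ on $[-1,T+2]$. Replace $v$, $u_h$ and $S_h(\cdot,\varphi)$ by $v/\Theta$, $u_h/\Theta$ and $S_h(\cdot,\Theta\varphi)/\Theta$. This changes $\kappa$ into $\kappa+\mu$ and $f$ into $f/\Theta$.

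Now (A1)--(A4) hold with $N=d+1$, $\Omega=(0,T+1)\times\R^d$ and $\theta=\frac12$. From here on, $F[\,\cdot\,]$ includes the time derivative. Let $\delta$ be as in Theorem~\ref{thm:main} or Theorem~\ref{thm:plane}. It remains to show that $\err_h(C\delta)\le C\sqrt\delta$ for small $h$. For the other values of $h$ the claim follows from boundedness.

Let $g_\varepsilon$ be a mollification of $g$ at scale $\varepsilon=\sqrt\delta$. Put
\[
\varphi=g_\varepsilon+K\varepsilon+Kt/\varepsilon,
\]
cut off smoothly for $t\notin[-1,T+1]$. For a large constant $K$, we have $\varphi\ge g$ at $t=0$, $F[\varphi]\ge1$ for $0\le t\le T$, and $\|\varphi\|_{C^k}\le C\varepsilon^{-k}$.

Suppose that $m=\sup(u_h-\varphi)>0$, and let $0<s<\min\{m,1\}$. Take a translate $\chi$ of a fixed bump function, $0\le\chi\le1$, which equals one at a node where $u_h-\varphi>m-s$. Then $u_h-\varphi+s\chi$ attains its maximum $m'>m$ at some node. There $u_h>\varphi$, so the node is interior. By (A4), at this node
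\[
0\ge S_h(\cdot,\varphi-s\chi+m')\ge1-Cs-Ch^a\varepsilon^{-k}.
\]
This is impossible for small $s$ and $h$. Hence $u_h\le\varphi$, and the lower bound is symmetric. So $|u_h-g|\le C\sqrt\delta$ for $t\le C\delta$. The same bound holds for $v$ by its H\"older continuity.
\end{proof}

\begin{example}
Let $\kappa=0$ and $h=T/n$, and let $\xi$ be a centred random vector with identity covariance and finite third moment. The game played in discrete time has the value $u_h(0,\cdot)=g$,
\[
u_h(t,x)=\sup_\alpha\inf_\beta\big\{hf+\mathbb{E}\,u_h(t-h,\,x+hb+\sqrt h\,\sigma\xi)\big\},\qquad t=h,2h,\dots,T.
\]
It is continuous and bounded by $\sup|g|+T\sup|f|$. Define $S_h$ as the difference of the two sides divided by $h$. This scheme is monotone, and Taylor's formula gives consistency with $a=\frac12$ and $k=3$. Corollary~\ref{cor:para} thus bounds the distance between the values of the discrete and continuous time games, even when both players control a degenerate diffusion matrix.
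\end{example}

\section{Discussion}

We have given an explicit convergence rate for monotone schemes for Isaacs equations with Lipschitz coefficients, with no assumption of convexity or nondegeneracy and in any dimension. The result is complete for stationary problems in the whole space and for the Cauchy problem. For Dirichlet problems, the H\"older continuity of $v$ up to the boundary and a bound for $\err_h$ must be supplied separately, for instance by barriers.

Whether an algebraic rate holds for $N\ge3$ remains open. Example~\ref{ex:lac} shows only that Proposition~\ref{prop:flat} cannot provide one, and Theorem~\ref{thm:plane} shows that this obstacle can be bypassed in the plane. The determinant identity used there is special to two variables. By \eqref{eq:general}, a polynomial radius in Proposition~\ref{prop:touch} would give an algebraic rate in the corresponding dimension. That proposition involves neither the equation nor the scheme, so it seems the natural place to look for an improvement.

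\end{document}
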